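\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{mathpazo,fullpage}
\usepackage[T1]{fontenc}
\usepackage[linesnumbered,vlined,ruled]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vx}{\bm{x}}
\newcommand{\vy}{\bm{y}}
\newcommand{\vz}{\bm{z}}
\newcommand{\vw}{\bm{w}}
\newcommand{\va}{\bm{a}}
\newcommand{\vb}{\bm{b}}
\newcommand{\vc}{\bm{c}}
\newcommand{\vp}{\bm{p}}
\newcommand{\val}{\bm{\alpha}}
\newcommand{\vzero}{\bm{0}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Hom}{\operatorname{Hom}}
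\newcommand{\wt}{\operatorname{wt}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Clique}{\operatorname{Clique}}
\newcommand{\ideal}[1]{\langle #1\rangle}

\title{Deterministic Factorization of Constant-Depth Circuits\\ in Quasipolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic quasipolynomial time algorithm that, given a constant-depth algebraic circuit over the rational numbers, outputs a constant-depth circuit for each of its irreducible factors, together with the multiplicities. Earlier deterministic algorithms needed subexponential time, even when the input was a sparse polynomial.

The improvement comes from an exponential lower bound. In characteristic zero, circuits of product-depth $\Delta$ for an explicit multilinear polynomial in $n$ variables have size $2^{n^{\varepsilon}}$, where $\varepsilon=\Omega(4^{-\Delta})$. This gives hitting sets of quasipolynomial size for circuits of every constant depth. To prove the lower bound, we show that all the gates of such a circuit have low degree modulo an ideal with few \emph{lopsided} generators. We then rule out such an ideal using a variant of a rank measure that OpenAI recently applied to homogeneous depth-five circuits.
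\end{abstract}

\section{Introduction}

A multivariate polynomial given by an algebraic circuit can be factored in randomized time polynomial in its size and degree, by the algorithms of Kaltofen \cite{K89} and Kaltofen and Trager \cite{KT90}. Removing the randomness is at least as hard as derandomizing polynomial identity testing (PIT) \cite{SV10}, and for general circuits the two problems are equivalent \cite{KSS15}. Unconditional algorithms have therefore been sought for classes of circuits that we know how to test.

Constant-depth circuits became such a class when Limaye, Srinivasan and Tavenas \cite{LST21} proved superpolynomial lower bounds for them. Through the work of Chou, Kumar and Solomon \cite{CKS19}, or that of Andrews and Forbes \cite{AF22}, these bounds give hitting sets of size $2^{s^{\varepsilon}}$ for circuits of size $s$, for every $\varepsilon>0$. The hitting sets were first used to find the factors of constant degree \cite{KRS24} (see also \cite{DST24}). Kumar, Ramanathan, Saptharishi and Volk \cite{KRSV24} then computed, in subexponential time, a list of circuits that includes every irreducible factor having a small constant-depth circuit. The circuits on their list have unbounded depth and use division, and some of them may not be factors at all.

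These defects have since been removed. Bhattacharjee, Kumar, Ramanathan, Saptharishi and Saraf \cite{BKRSS25} computed the complete factorization in subexponential time. Together with Rai, they showed that factors of constant-depth circuits have small constant-depth circuits, which can be found within the same time \cite{BKRRSS25}. Very recently, they reduced the problem in polynomial time to whitebox PIT \cite{BKRRSS26}.

The running time, however, has stayed subexponential. This is so even for sparse polynomials, for which \cite{KRSV24} asks whether quasipolynomial time is possible. Faster algorithms are known under degree restrictions on the input or on the factors sought \cite{BSV20,KRS24,CS26,BKRS26}. The obstacle is that quasipolynomial hitting sets require exponential lower bounds, whereas the bounds of \cite{LST21} and their refinements \cite{BDS22,For24} are only quasipolynomial. In this paper we prove exponential lower bounds for every constant depth, and obtain a quasipolynomial time factorization algorithm from them.

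\subsection{Our Results}

The \emph{product-depth} of a circuit is the largest number of product gates on a path, and its \emph{bit-size} is the length of its description. All the constants hidden in the next three theorems are absolute.

\begin{theorem}[Factoring constant-depth circuits in quasipolynomial time]\label{thm:main}
There is a deterministic algorithm with the following behaviour. Its input is a circuit over $\Q$ of bit-size $s$ and product-depth $\Delta$, with $1\le\Delta\le\log\log s$, computing a non-zero polynomial $f$. Its output consists of a number $\kappa\in\Q$, circuits for polynomials $g_1,\dots,g_k$, and positive integers $e_1,\dots,e_k$, such that the following hold.
\begin{enumerate}
\item The $g_l$ are irreducible over $\Q$, no two are proportional, and $f=\kappa\, g_1^{e_1}\cdots g_k^{e_k}$.
\item Each output circuit is division-free, has product-depth at most $\Delta+2$, and has bit-size $s^{O(\Delta)}$.
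\end{enumerate}
The running time is $2^{(\log s)^{O(4^{\Delta})}}$.
\end{theorem}

For constant $\Delta$, this replaces the time bound $2^{s^{\varepsilon}}$ of \cite{KRSV24,BKRSS25,BKRRSS25} by $2^{\poly(\log s)}$. The running time is still $2^{s^{o(1)}}$ for $\Delta\le(\frac12-\varepsilon)\log\log s$, whereas the identity test of \cite{LST21} is stated for depth $o(\log\log\log s)$.

The main work is in the following lower bound. It concerns the multilinear polynomial
\[
\Clique_{\nu,d}(\vz,\bm{\xi}):=\sum_{\substack{S\subseteq[\nu]\\|S|=d}}\ \prod_{i\in S}z_i\prod_{\substack{i,j\in S\\ i<j}}\xi_{ij}.
\]

\begin{theorem}[Exponential lower bound]\label{thm:lb}
Let $d\ge2$ and $\Delta\ge1$, and put $\gamma=\frac14\, d^{4^{-\Delta}}$. Over any field of characteristic zero, every circuit of product-depth at most $\Delta$ for $\Clique_{28d^2,d}$ has size at least $2^{\gamma}/(600\,d^3)$.
\end{theorem}

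The polynomial has $O(d^4)$ variables, and the circuit need not be homogeneous or multilinear. In characteristic zero, this answers the question of proving exponential lower bounds for constant-depth formulas \cite[Open Problem 1.2]{AGKST23}.

\begin{theorem}[Quasipolynomial hitting sets]\label{thm:hs}
Given $N\ge4$, $n\le N$ and $\Delta\ge1$, put $L=4^{\Delta}\log N$. A set $\cH\subseteq\Z^n$ with the following property can be listed deterministically in time $2^{L^{O(4^\Delta)}}$. If $f$ is a non-zero $n$-variate polynomial of degree at most $N$ over a field of characteristic zero, and $f$ has a circuit of size at most $N$ and product-depth at most $\Delta$, then $f$ is non-zero at some point of $\cH$.
\end{theorem}

\paragraph*{Sparse polynomials.}
A sparse polynomial, with exponents written in unary, is a circuit of product-depth one. Theorem~\ref{thm:main} therefore answers the question of \cite{KRSV24} mentioned above. The factors can also be obtained as lists of monomials.

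\begin{corollary}[Sparse factors and divisibility]\label{cor:sparse}
Fix $\Delta$. Given non-zero polynomials $f$ and $g$ as circuits over $\Q$ of bit-size $s$ and product-depth $\Delta$, and an integer $m$, the following can be done deterministically in time $2^{\poly(\log(sm))}$.
\begin{enumerate}
\item List, as sums of monomials, exactly those irreducible factors of $f$ that have at most $m$ monomials, with their multiplicities.
\item Decide whether $g$ divides $f$.
\end{enumerate}
\end{corollary}

\paragraph*{Dependence on the field.}
The lower bound uses formal logarithms and a positivity argument over the reals, so we prove it only in characteristic zero. The algorithm also needs to factor dense bivariate polynomials, which can be done in deterministic polynomial time over $\Q$.

\subsection{Open Problems}
\begin{itemize}
\item Can the exponent $O(4^\Delta)$ be replaced by $\poly(\Delta)$? An exponent $o(\Delta)$ would have consequences beyond constant depth. A branching program of size $s$ has a circuit of product-depth $\Delta$ and size $s^{O(s^{1/\Delta})}$, and $f+yz$ is irreducible exactly when $f\ne0$. Hence such an exponent would give subexponential time PIT for branching programs.
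\item Can sparse polynomials be factored in deterministic polynomial time, with the factors output as circuits?
\item Does Theorem~\ref{thm:hs} hold in small characteristic $p$? This would seem to need lower bounds for the powers $P^{p^j}$ of an explicit polynomial $P$, which our argument does not provide.
\end{itemize}

\subsection*{Organization}
Section~\ref{sec:overview} outlines the argument and its relation to earlier work, and Section~\ref{sec:notation} fixes notation. Section~\ref{sec:lopsided} proves Theorem~\ref{thm:lb} and can be read on its own. Section~\ref{sec:hs} constructs the hitting sets, and Section~\ref{sec:algo} gives the algorithm. Standard tools are collected in Appendix~\ref{sec:blocks}.

\section{Proof Overview}\label{sec:overview}

Split the variables into two groups $\vx$ and $\vy$. Give each $\vx$-variable weight $-1$ and each $\vy$-variable weight $\sqrt2$. Call a polynomial \emph{lopsided} if all its monomials have the same weight, and this weight is at least $\gamma$ in absolute value. We bound, from above and from below, the number of lopsided polynomials needed to generate an ideal containing a given polynomial of degree $d$ and weight close to zero.

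\medskip\noindent\textbf{Taking powers modulo an ideal: }
Let $h$ have degree at most $T$ and no constant term. Write $h=h_++h_-$ according to the sign of the weight. Since $\sqrt2$ is badly approximable, every monomial of $h$ has weight $\Omega(1/T)$ in absolute value. Weights cannot cancel inside a power of $h_+$, so the components of $h_+^a$ of degree $\Omega(\gamma T^2)$ are lopsided, and the same is true for $h_-$. Up to degree $d$ there are only $O(d^3)$ such components. Modulo the ideal they generate, \emph{every} power series in $h$ has degree $O(\gamma T^2)$.

\medskip\noindent\textbf{Passing through the circuit: }
After a shift of the variables, a product gate computes a scalar multiple of $\exp\bigl(\sum_i\ln(1+h_i)\bigr)$. Sums do not increase degrees, so a layer of product gates costs two rounds of the previous step. For a circuit of size $s$ and product-depth $\Delta$, we obtain an ideal with $O(d^3s)$ lopsided generators, modulo which the output has degree less than $(4\gamma)^{4^\Delta}$. If this number is $d$, then the degree-$d$ part of the output lies in the ideal.

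\medskip\noindent\textbf{Counting generators by rank: }
We let polynomials act by multiplication on the multilinear monomials of a fixed bidegree. The bidegree is chosen so that multiplying by a polynomial of weight $w$ changes the dimension of the space by a factor of about $2^{w}$. A multiple of a lopsided polynomial, if its own weight is close to zero, has a factor of weight at most $-\gamma$. Multiplying by this factor first shows that the action has relative rank $O(2^{-\gamma})$. On the other hand, a suitable restriction of the clique polynomial acts with relative rank $\Omega(1)$. Hence $\Omega(2^\gamma)$ generators are needed.

\medskip\noindent\textbf{From the lower bound to the factors: }
Constant-depth circuits are closed under factoring, so the generator of Kabanets and Impagliazzo \cite{KI04} turns the lower bound into a hitting set. We restrict $f$ to one plane for each point of the hitting set and factor the restrictions. This determines which factors of a univariate restriction of $f$ come from the same factor of $f$. Each group is then lifted by a closed formula.

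\paragraph*{Differences with \cite{OAI26} and \cite{LST21}: }
The closest earlier work is OpenAI's $n^{\Omega(\sqrt n)}$ lower bound for homogeneous $\Sigma\Pi\Sigma\Pi\Sigma$ circuits \cite{OAI26}. It measures the rank of the operator $P(\partial_{\vx},\vy)$. It bounds this rank from above by reordering commuting factors so as to pass through a small space, and from below by traces. We take both ideas from there. Our measure is a multilinear variant, in the spirit of the projected shifted partials of \cite{KLSS14}, where the trace bound also appears. The use of two weights in the ratio $\sqrt2$, and the resulting quadratic loss in degree, come from \cite{LST21}; see also the residue method of \cite{AGKST23}. Expressing products through power sums goes back to \cite{SW01}.

The new ingredient is the treatment of the circuit in Section~\ref{sec:structure}. The proof in \cite{LST21} converts the circuit into a set-multilinear one at a cost of $d^{O(d)}$, which confines it to logarithmic degree. Homogenization alone costs $2^{O(\sqrt d)}$ and doubles the product-depth. This is affordable at depth three, where an exponential bound thus already follows from \cite{OAI26}, but it swamps a bound of the form $2^{d^{\varepsilon}}$ with $\varepsilon<1/2$. Working modulo an ideal, we never expand a product into exponentially many terms, and we lose only a factor of $O(d^3)$.

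\paragraph*{Relation to \cite{BKRSS25,BKRRSS25}: }
Closure under factoring, its use in the analysis of the Kabanets--Impagliazzo generator, and the reduction from factoring to hitting sets are due to these papers. For constant $\Delta$, a quasipolynomial time algorithm follows from Theorem~\ref{thm:hs} and their reduction, or that of \cite{BKRRSS26}. Sections~\ref{sec:hs} and~\ref{sec:algo} follow their plan. We give short proofs there to keep the paper self-contained and to track the dependence on $\Delta$.

\section{Notations and preliminaries}\label{sec:notation}
\begin{itemize}
\item $\F$ denotes a field of characteristic zero, and bold letters denote tuples. $\Hom_j(f)$ is the homogeneous part of $f$ of degree $j$, and $\Hom_{\le j}(f)$ is the sum of the parts of degree at most $j$.
\item $\log$ is the logarithm to base $2$. When $h$ has no constant term, $\ln(1+h)$ and $\exp(h)$ are the usual formal power series, and $(1+h)^{1/e}:=\exp(\frac1e\ln(1+h))$.
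\item Circuits have unbounded fan-in and no division. Sum gates compute linear combinations of their inputs. The \emph{size} is the number of gates (including leaves) plus the number of wires. We assume that every variable labels a leaf, so the size is at least the number of variables.
\item A circuit of size $s$ and product-depth $\Delta$ has degree at most $s^\Delta$. Substituting affine forms for the variables, or taking linear combinations of circuits, does not increase the product-depth. The $(\Sigma\Pi)^{(\Delta)}$-circuits of \cite{KRSV24} have product-depth $\Delta$.
\item A set \emph{hits} a polynomial if the polynomial is zero, or is non-zero at some point of the set.
\end{itemize}

We use Hensel's lemma in the following classical form.

\begin{lemma}[Hensel's lemma]\label{lem:hensel}
Let $F\in\F[\vx][y]$ be monic in $y$, and let $F(\vzero,y)=uv$ with $u,v\in\F[y]$ monic and coprime. There is a unique pair $U,V\in\F[[\vx]][y]$, both monic in $y$, such that $F=UV$, $U(\vzero,y)=u$ and $V(\vzero,y)=v$.
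\end{lemma}

We call $U$ the \emph{lift} of $u$.

\section{Lopsided ideals}\label{sec:lopsided}

In this section we fix an integer $d\ge2$ and a real number $\gamma>1/4$. We put $n=14d^2$, and use the $2n$ variables $\vz=(\vx,\vy)$, where $\vx$ and $\vy$ have $n$ variables each. A monomial has \emph{bidegree} $(i,j)$ if it has degree $i$ in $\vx$ and degree $j$ in $\vy$. Its \emph{weight} is
\[
\wt(i,j):=\sqrt2\,j-i.
\]
Weights add under multiplication. For $(i,j)\ne(0,0)$, the integer $2j^2-i^2$ is non-zero, and so
\begin{equation}\label{eq:dioph}
|\wt(i,j)|=\frac{|2j^2-i^2|}{\sqrt2\,j+i}\ \ge\ \frac1{2(i+j)}.
\end{equation}

We work in the ring $R:=\F[\vz]/\ideal{\vz}^{d+1}$, whose elements we identify with polynomials of degree at most $d$. This ring is graded by bidegree. A \emph{component} of an element is its part of one bidegree. An element has at most $\binom{d+2}2\le3d^2$ non-zero components. Elements with no constant term are nilpotent, so they can be substituted into power series.

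\begin{definition}[Lopsided ideals]
An element of $R$ is \emph{lopsided} if it is bihomogeneous of a bidegree $(i,j)$ with $|\wt(i,j)|\ge\gamma$. A \emph{lopsided ideal with $K$ generators} is an ideal of $R$ generated by at most $K$ lopsided elements. For such an ideal $I$ and a real number $T$, we write $\deg_I(h)\le T$ if every component of $h$ of total degree greater than $T$ lies in $I$.
\end{definition}

A lopsided ideal contains all the components of each of its elements. Hence $\deg_I(h)\le T$ holds if and only if $h$ is congruent modulo $I$ to an element of degree at most $T$. This property is preserved under taking linear combinations and under enlarging $I$.

\subsection{Constant-depth circuits modulo a lopsided ideal}\label{sec:structure}

The following lemma is the heart of the paper.

\begin{lemma}[Power series of a low-degree element]\label{lem:powers}
Let $I$ be a lopsided ideal and let $T\ge1$. Suppose that $h\in R$ has no constant term and that $\deg_I(h)\le T$. By adding at most $6d^3$ lopsided generators to $I$, we can obtain an ideal $I'$ such that
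\[
\deg_{I'}(\varphi(h))\le4\gamma T^2\qquad\text{for every }\varphi\in\F[[t]].
\]
\end{lemma}

\begin{proof}
Among the components of $h$ of degree at most $T$, let $h_+$ be the sum of those of positive weight, and let $h_-$ be the sum of those of negative weight. By \eqref{eq:dioph}, only constants have weight zero. Hence $h\equiv h_++h_-\pmod I$.

A monomial of $h_+$ of degree $e$ has $1\le e\le T$, so by \eqref{eq:dioph} its weight is at least $1/(2e)\ge e/(2T^2)$. Both weight and degree are additive. Therefore, for every $a\ge1$, each monomial of $h_+^a$ of degree $e$ has weight at least $e/(2T^2)$. In particular, the components of $h_+^a$ of degree greater than $2\gamma T^2$ are lopsided. The same argument applies to $h_-^a$, with the signs reversed.

Let $I'$ be obtained by adding to $I$ all the components of degree greater than $2\gamma T^2$ of $h_+^a$ and $h_-^a$, for $1\le a\le d$. There are at most $2d\cdot3d^2$ of them. Higher powers of $h_+$ and $h_-$ vanish in $R$. Thus every power of $h_+$ or $h_-$ is congruent modulo $I'$ to an element of degree at most $2\gamma T^2$.

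Finally, $\varphi(h)\equiv\varphi(h_++h_-)\pmod{I'}$, and the right-hand side is a linear combination of products $h_+^ah_-^b$. Each of these is congruent to an element of degree at most $4\gamma T^2$.
\end{proof}

\begin{lemma}[Structure of constant-depth circuits]\label{lem:structure}
Let $P\in\F[\vz]$ have a circuit of size $s$ and product-depth at most $\Delta$. There are a point $\vc\in\F^{2n}$ and a lopsided ideal $I$ with $6d^3s$ generators such that the image of $P(\vz+\vc)$ in $R$ satisfies
\[
\deg_I\bigl(P(\vz+\vc)\bigr)\le(4\gamma)^{4^\Delta-1}.
\]
\end{lemma}

\begin{proof}
Since $\F$ is infinite, we can choose $\vc$ so that every gate computing a non-zero polynomial is non-zero at $\vc$. For a gate $v$ computing $p_v$, let $h_v$ be the image of $p_v(\vz+\vc)$ in $R$. Put $T_j=(4\gamma)^{4^j-1}$. As $4\gamma>1$, we have $1=T_0\le T_1\le\cdots$.

We start with $I=0$ and visit the gates in topological order, enlarging $I$ as we go. We maintain the invariant that $\deg_I(h_v)\le T_j$ for every visited gate $v$, where $j$ is the product-depth of the subcircuit rooted at $v$. No new generators are needed at a leaf, at a sum gate, or at a gate computing zero.

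Let $v$ be a product gate of product-depth $j$ with $p_v\ne0$. Its inputs $v_1,\dots,v_r$, listed with repetition, compute non-zero polynomials. By the choice of $\vc$, we can write $h_{v_i}=\beta_i(1+h_i)$, where $\beta_i\in\F$ is non-zero and $h_i$ has no constant term. The invariant gives $\deg_I(h_i)\le T_{j-1}$. We have
\[
h_v=\beta_1\cdots\beta_r\cdot\exp(\sigma),\qquad\text{where}\quad\sigma=\sum_{i=1}^r\ln(1+h_i).
\]
Apply Lemma~\ref{lem:powers} to each of $h_1,\dots,h_r$ in turn. Afterwards $\deg_I(\sigma)\le4\gamma T_{j-1}^2$. The element $\sigma$ has no constant term, so we can apply Lemma~\ref{lem:powers} once more, to $\sigma$. Afterwards
\[
\deg_I(h_v)\le4\gamma\,(4\gamma T_{j-1}^2)^2=(4\gamma)^3\,T_{j-1}^4=T_j.
\]
In total, the lemma is applied at most once for each wire and at most once for each gate.
\end{proof}

\subsection{A rank measure}

Put $m=\lfloor d/(1+\sqrt2)\rfloor$ and $k=d-m$. Then $\wt(k,m)=(1+\sqrt2)m-d$, so
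\begin{equation}\label{eq:balanced}
-(1+\sqrt2)<\wt(k,m)\le0.
\end{equation}
Put $a=\lfloor2n/3\rfloor$ and $b=\lfloor n/(1+2^{\sqrt2})\rfloor$. Consider the commutative algebra $\F[\vz]/\ideal{z_1^2,\dots,z_{2n}^2}$. For $0\le i,j\le d$, let $M_{i,j}$ be its subspace spanned by the multilinear monomials of bidegree $(a+i,b+j)$, and let
\[
N_{i,j}:=\dim M_{i,j}=\binom n{a+i}\binom n{b+j}.
\]
Lemma~\ref{lem:binom}, applied with $\rho=1/2$ and with $\rho=2^{\sqrt2}$, gives
\begin{equation}\label{eq:dims}
\tfrac14\cdot2^{\wt(i,j)}\ \le\ N_{i,j}/N_{0,0}\ \le\ 4\cdot2^{\wt(i,j)}.
\end{equation}

\begin{definition}[The measure]
For a bihomogeneous polynomial $P$ of bidegree $(k,m)$, let $\Gamma(P)$ be the rank of the linear map $M_{0,0}\to M_{k,m}$ given by multiplication by $P$.
\end{definition}

The map depends linearly on $P$, so $\Gamma$ is subadditive.

\begin{lemma}[Lopsided ideals have low rank]\label{lem:upper}
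If $P$ is bihomogeneous of bidegree $(k,m)$ and lies in a lopsided ideal with $K$ generators, then $\Gamma(P)\le4K\cdot2^{-\gamma}N_{0,0}$.
\end{lemma}

\begin{proof}
Express $P$ in terms of the generators and take the component of bidegree $(k,m)$. Since $k+m=d$, this gives an identity of polynomials $P=\sum_lQ_lQ_l'$ with at most $K$ terms. Here $Q_l$ is lopsided, $Q_l'$ is bihomogeneous, and their bidegrees add up to $(k,m)$.

By \eqref{eq:balanced}, the weights of $Q_l$ and $Q_l'$ have sum at most $0$. So if $Q_l$ has weight at least $\gamma$, then $Q_l'$ has weight at most $-\gamma$. In either case, one of the two factors has a bidegree $(i,j)$ with $\wt(i,j)\le-\gamma$. Multiplying by this factor first, we see that multiplication by $Q_lQ_l'$ factors through $M_{i,j}$. By \eqref{eq:dims}, $\Gamma(Q_lQ_l')\le N_{i,j}\le4\cdot2^{-\gamma}N_{0,0}$. The lemma follows by subadditivity.
\end{proof}

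\begin{lemma}[The clique polynomial has high rank]\label{lem:lower}
There is an assignment of values $\pm1$ to the variables $\bm\xi$ for which the component $P$ of bidegree $(k,m)$ of $\Clique_{2n,d}(\vz,\bm\xi)$ satisfies $\Gamma(P)\ge N_{0,0}/24$.
\end{lemma}

\begin{proof}
Choose the $\xi_{ij}\in\{\pm1\}$ independently and uniformly. For $S\subseteq[2n]$, let $\epsilon_S$ be the product of the $\xi_{ij}$ over the pairs $i<j$ in $S$. Identify multilinear monomials with subsets of $[2n]$. Let $B$ be the matrix of the map, with rows indexed by the monomials $X$ of $M_{0,0}$ and columns by the monomials $Y$ of $M_{k,m}$. Then $B_{X,Y}=\epsilon_{Y\setminus X}$ if $X\subseteq Y$, and $B_{X,Y}=0$ otherwise. As $B$ is an integer matrix, its rank over $\F$ equals its rank over the reals.

Let $Z>0$ be the number of non-zero entries of $B$, which does not depend on the signs. By symmetry, each row has $Z/N_{0,0}$ of them and each column has $Z/N_{k,m}$. We have $\tr(BB^{\top})=Z$ and
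\[
\tr\bigl((BB^{\top})^2\bigr)=\sum_{X,X'\subseteq Y\cap Y'}\epsilon_{Y\setminus X}\,\epsilon_{Y\setminus X'}\,\epsilon_{Y'\setminus X'}\,\epsilon_{Y'\setminus X},
\]
where the sum is over rows $X,X'$ and columns $Y,Y'$.

Consider a term with $X\ne X'$ and $Y\ne Y'$. Since $|X|=|X'|$ and $|Y|=|Y'|$, we can pick $p\in X\setminus X'$ and $q\in Y\setminus Y'$. Then $p\in Y'$ and $q\notin Y'$, so $p\ne q$ and $q\notin X'$. The set $Y\setminus X'$ contains both $p$ and $q$. The set $Y\setminus X$ does not contain $p$, and the other two sets do not contain $q$. Hence the sign of the pair $\{p,q\}$ occurs exactly once in the term, and the term has expectation zero.

There are $N_{0,0}(Z/N_{0,0})^2$ terms with $X=X'$, and $N_{k,m}(Z/N_{k,m})^2$ terms with $Y=Y'$. So for some choice of signs,
\[
\tr\bigl((BB^{\top})^2\bigr)\le Z^2\left(\frac1{N_{0,0}}+\frac1{N_{k,m}}\right).
\]
The Cauchy--Schwarz inequality, applied to the non-zero eigenvalues of $BB^\top$, now gives
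\[
\rank B\ \ge\ \frac{\tr(BB^{\top})^2}{\tr((BB^{\top})^2)}\ \ge\ \left(\frac1{N_{0,0}}+\frac1{N_{k,m}}\right)^{-1}.
\]
By \eqref{eq:balanced} and \eqref{eq:dims}, $N_{k,m}\ge2^{-3-\sqrt2}N_{0,0}\ge N_{0,0}/23$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

Take $\gamma=\frac14d^{4^{-\Delta}}$, which exceeds $1/4$. Suppose that $\Clique_{2n,d}$ has a circuit of size $s$ and product-depth at most $\Delta$. Substitute the signs of Lemma~\ref{lem:lower} for $\bm\xi$. We obtain a circuit of size at most $s$ for a homogeneous polynomial $\tilde P(\vz)$ of degree $d$, whose component $P$ of bidegree $(k,m)$ has $\Gamma(P)\ge N_{0,0}/24$.

Lemma~\ref{lem:structure} gives a point $\vc$ and a lopsided ideal $I$ with $6d^3s$ generators such that
\[
\deg_I\bigl(\tilde P(\vz+\vc)\bigr)\le(4\gamma)^{4^\Delta-1}=\frac d{4\gamma}<d.
\]
A shift does not change the part of top degree, so $P$ is also a component of $\tilde P(\vz+\vc)$. It has degree $d$, and hence $P\in I$. By Lemma~\ref{lem:upper},
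\[
N_{0,0}/24\ \le\ \Gamma(P)\ \le\ 24\,d^3s\cdot2^{-\gamma}N_{0,0}.
\]
Thus $s\ge2^\gamma/(576\,d^3)$. \qed

\section{Hitting sets}\label{sec:hs}

\subsection{Circuits for lifts and factors}\label{sec:lifts}

From now on $\vx=(x_1,\dots,x_n)$ with $n$ arbitrary, and $y$ is a single variable. Let $f\in\F[\vx]$ have degree $D\ge1$, and let $f=\kappa\prod_lg_l^{e_l}$ be its factorization into pairwise non-proportional irreducibles. Write $g^{\mathrm{top}}$ for the homogeneous part of top degree of a polynomial $g$. For $\val,\va\in\F^n$ with $f^{\mathrm{top}}(\val)\ne0$, put
\begin{equation}\label{eq:F}
F(\vx,y):=\frac{f(\va+\vx+y\val)}{f^{\mathrm{top}}(\val)},\qquad
G_l(\vx,y):=\frac{g_l(\va+\vx+y\val)}{g_l^{\mathrm{top}}(\val)},\qquad
F_0(y):=F(\vzero,y).
\end{equation}
These polynomials are monic in $y$, and $F$ has degree $D$ both in $y$ and in total. The substitution $\vx\mapsto\va+\vx+y\val$ is an automorphism of $\F[\vx,y]$. So the $G_l$ are distinct and irreducible, and $F=\prod_lG_l^{e_l}$.

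\begin{definition}[Good pairs]
The pair $(\val,\va)$ is \emph{good} for $f$ if $f^{\mathrm{top}}(\val)\ne0$ and $\prod_lG_l(\vzero,y)$ is square-free.
\end{definition}

Fix $\val$ with $f^{\mathrm{top}}(\val)\ne0$, and let $G^*$ be the product of the $G_l$ for $\va=\vzero$. Let $\delta_{\val}(\vx)$ be the resultant of $G^*$ and $\partial_yG^*$ with respect to $y$. By Gauss' lemma $G^*$ is square-free over $\F(\vx)$, so $\delta_{\val}\ne0$. The Sylvester matrix shows that $\deg\delta_{\val}\le2D^2$. The pair $(\val,\va)$ is good if and only if $\delta_{\val}(\va)\ne0$. In particular, good pairs exist.

The next lemma expresses a lift, to any precision, as a product of powers of shifts of $f$. It takes the place of the formula of Furstenberg used in \cite{BKRRSS25}.

\begin{lemma}[A formula for lifts]\label{lem:formula}
Let $F_0=uv$ with $u,v$ monic and coprime, let $U$ be the lift of $u$, and let $E\ge1$. Let $c,c_1,\dots,c_{DE}\in\F$ be non-roots of $F_0$, with the $c_j$ distinct. There are $\lambda_1,\dots,\lambda_{DE}\in\F$ such that
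\[
\ln\frac{U(\vx,c)}{u(c)}\ \equiv\ \sum_{j=1}^{DE}\lambda_j\ln\frac{F(\vx,c_j)}{F_0(c_j)}\pmod{\ideal{\vx}^{E+1}}.
\]
Over $\Q$, the $\lambda_j$ can be computed from $u$, $v$, $c$ and the $c_j$ in polynomial time.
\end{lemma}

\begin{proof}
For a monic $p\in\F[y]$, let $W_p:=\{A/p^E: A\in\F[y],\ \deg A<E\deg p\}$. Partial fractions give $W_{F_0}=W_u\oplus W_v$. Let $\pi$ be the projection onto $W_u$. If $V$ is the lift of $v$, then in $\F[y,1/F_0][[\vx]]$ we have
\[
\ln(F/F_0)=\ln(U/u)+\ln(V/v).
\]
The difference $U-u$ lies in $\ideal{\vx}$ and has $y$-degree less than $\deg u$. Expanding $\ln(1+(U-u)/u)$, we see that every $\vx$-monomial of degree at most $E$ has its coefficient in $W_u$. The same holds for $\ln(V/v)$ and $W_v$. So, on these monomials, $\pi$ maps the coefficients of $\ln(F/F_0)$ to those of $\ln(U/u)$.

The space $W_{F_0}$ has dimension $DE$, and none of its non-zero elements vanishes at all the $c_j$. Hence the evaluations at the $c_j$ form a basis of its dual. There are therefore $\lambda_j\in\F$ with $(\pi\psi)(c)=\sum_j\lambda_j\psi(c_j)$ for all $\psi\in W_{F_0}$, and they can be found by linear algebra. Applying this identity to each coefficient proves the congruence.
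\end{proof}

\begin{lemma}[Circuits for lifts]\label{lem:lift-circuit}
Suppose that $f$ has a circuit of size $s$ and product-depth $\Delta$. Let $u,v,U,E,c$ be as in Lemma~\ref{lem:formula}, let $e\ge1$ be an integer, and put $\Phi=(U(\vx,c)/u(c))^{1/e}$. Then $\Hom_{\le E}(\Phi)$, and $\Hom_j(\Phi)$ for each $j\le E$, have circuits of size $\poly(s,D,E)$ and product-depth $\Delta+2$. Over $\Q$, these circuits can be constructed from the circuit for $f$ and from $\val,\va,f^{\mathrm{top}}(\val),u,v,c,e$, in time polynomial in $E$, $D$ and the bit-size of these data.
\end{lemma}

\begin{proof}
Take $c_1,\dots,c_{DE}$ to be the smallest non-negative integers that are not roots of $F_0$. Put
\[
\phi_j=\frac{F(\vx,c_j)}{F_0(c_j)}-1,\qquad
\sigma=\frac1e\sum_{j=1}^{DE}\lambda_j\sum_{r=1}^E\frac{(-1)^{r-1}}r\,\phi_j^r,\qquad
\tilde\Phi=\sum_{r=0}^E\frac{\sigma^r}{r!}.
\]
Each $\phi_j$ has product-depth $\Delta$ and no constant term. So $\tilde\Phi$ has product-depth $\Delta+2$, size $\poly(s,D,E)$ and degree at most $DE^2$. By Lemma~\ref{lem:formula}, $\tilde\Phi\equiv\Phi$ modulo $\ideal{\vx}^{E+1}$. We extract the required homogeneous parts using Lemma~\ref{lem:interp}.
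\end{proof}

\begin{corollary}[Closure under factoring; cf.\ \cite{BKRRSS25}]\label{cor:closure}
If $f$ has degree $D$ and a circuit of size $s$ and product-depth $\Delta$, then each irreducible factor of $f$ has a circuit of size $\poly(s,D)$ and product-depth $\Delta+2$.
\end{corollary}

\begin{proof}
Choose a good pair and a non-root $c$ of $F_0$, and put $\vp=\va+c\val$. The polynomial $u=G_l(\vzero,y)^{e_l}$ is coprime to $F_0/u$, and by uniqueness its lift is $U=G_l^{e_l}$. Therefore
\begin{equation}\label{eq:factor}
\left(\frac{U(\vx,c)}{u(c)}\right)^{1/e_l}=\frac{G_l(\vx,c)}{G_l(\vzero,c)}=\frac{g_l(\vp+\vx)}{g_l(\vp)}.
\end{equation}
This polynomial has degree at most $D$. Apply Lemma~\ref{lem:lift-circuit} with $E=D$, and substitute $\vx-\vp$ for $\vx$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hs}}

We use the argument of Kabanets and Impagliazzo \cite{KI04} with the designs of Nisan and Wigderson \cite{NW94}. We may assume that $N$ is a power of two. For an absolute integer constant $C$, to be chosen below, put
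\[
\gamma=CL^2,\qquad d=(4\gamma)^{4^{\Delta+3}},\qquad P=\Clique_{28d^2,d}.
\]
Let $\mu=O(d^4)$ be the number of variables of $P$. Note that $\mu=L^{O(4^\Delta)}$.

Let $q$ be a prime with $\mu\le q\le2\mu$, and fix a set $A\subseteq\F_q$ of size $\mu$. Let $S_1,\dots,S_n\subseteq A\times\F_q$ be the graphs over $A$ of $n$ distinct polynomials of degree at most $\log N$. Then $|S_i|=\mu$, and $|S_i\cap S_j|\le\log N$ for $i\ne j$. Let $\vw$ be a tuple of $\mu q$ variables indexed by $A\times\F_q$, and define
\[
\cG(\vw):=\bigl(P(\vw|_{S_1}),\dots,P(\vw|_{S_n})\bigr),\qquad
\cH:=\bigl\{\cG(\vw):\vw\in\{0,1,\dots,N\mu\}^{\mu q}\bigr\}.
\]
Evaluating $P$ from its definition, we can list $\cH$ in time $2^{\poly(\mu,\log N)}=2^{L^{O(4^\Delta)}}$.

Let $f$ be as in the theorem. The composition $f\circ\cG$ has degree at most $N\mu$, so it suffices to show that it is non-zero. Suppose that $f\circ\cG=0$. Substitute $P(\vw|_{S_i})$ for $x_i$ for $i=1,2,\dots$ in turn, and let $i$ be the first step at which the polynomial becomes zero. In the polynomial just before this step, fix $x_{i+1},\dots,x_n$ and the $\vw$-variables outside $S_i$ to constants that keep it non-zero. We obtain a non-zero polynomial $H(\vw|_{S_i},x_i)$ of degree at most $N\mu$ that vanishes when $x_i=P(\vw|_{S_i})$.

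After this fixing, each $P(\vw|_{S_j})$ with $j<i$ is multilinear in at most $\log N$ variables, so it is a sum of at most $N$ monomials. Hence $H$ has a circuit of size $\poly(N,\mu)$ and product-depth $\Delta+1$. The polynomial $x_i-P(\vw|_{S_i})$ is an irreducible factor of $H$. Applying Corollary~\ref{cor:closure} and setting $x_i=0$, we get a circuit for $P$ of size $\poly(N,\mu)$ and product-depth $\Delta+3$. Theorem~\ref{thm:lb} now gives $2^\gamma\le600\,d^3\cdot\poly(N,\mu)$. Taking logarithms,
\[
CL^2=\gamma\le O(\log N+\log d)\le O\bigl(L\log(4CL^2)\bigr)\le O\bigl(L^2\log(4C)\bigr),
\]
where the implied constants are absolute and do not depend on $C$. This is false for a large enough $C$. \qed

\section{Computing the factors}\label{sec:algo}

In Algorithm~\ref{alg:main}, $C'$ is a sufficiently large absolute constant. The polynomials $F$ and $F_0$ are those of \eqref{eq:F}. Restrictions of $f$ to lines and planes are computed by evaluation and interpolation.

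\begin{algorithm}[ht]
\caption{Factoring a circuit of small product-depth}\label{alg:main}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{A circuit of bit-size $s$ and product-depth $\Delta$ for a non-zero $f\in\Q[x_1,\dots,x_n]$.}
\Output{Circuits for the irreducible factors of $f$, with multiplicities.}
\BlankLine
Compute the set $\cH$ of Theorem~\ref{thm:hs} for $N=s^{C'\Delta}$ and product-depth $\Delta+6$.\;
Choose $\val\in\cH$ maximizing $D:=\deg_tf(t\val)$. If $D=0$, return the constant $f(\vzero)$.\label{ln:alpha}\;
For $i=1,\dots,n$, replace $\alpha_i$ by a value in $\{0,\dots,D\}$ that keeps $\deg_tf(t\val)=D$.\label{ln:alpha2}\;
Choose $\va\in\cH$ maximizing the number of distinct complex roots of $f(\va+y\val)$.\label{ln:a}\;
For $i=1,\dots,n$, replace $a_i$ by a value in $\{0,\dots,2D^2\}$ that keeps this number unchanged.\label{ln:a2}\;
Factor $F_0=p_1^{m_1}\cdots p_r^{m_r}$, where the $p_i\in\Q[y]$ are distinct, monic and irreducible.\;
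Start with the graph on $[r]$ that has no edges.\;
\For{$\vb\in\cH$}{
  Factor $F(t\vb,y)$ in $\Q[t,y]$.\;
  For each irreducible factor $B$, join all pairs $i,j$ such that $p_i$ and $p_j$ divide $B(0,y)$.\;
}
Choose $c\in\{0,\dots,D\}$ with $F_0(c)\ne0$, and put $\vp=\va+c\val$. Output $\kappa=f(\vp)$.\;
\For{each connected component $S$ of the graph}{
  Let $u=\prod_{i\in S}p_i^{m_i}$, let $U$ denote its lift, and let $e=m_i$ for any $i\in S$.\;
  Use Lemma~\ref{lem:lift-circuit} to construct a circuit for $\Hom_{\le D}\bigl((U(\vx,c)/u(c))^{1/e}\bigr)$.\;
  Substitute $\vx-\vp$ for $\vx$, and output the resulting circuit with multiplicity $e$.\;
}
\end{algorithm}

\subsection{Proof of correctness of Algorithm~\ref{alg:main}}

Since $\deg f\le s^\Delta$, we can choose $C'$ so that $N$ exceeds each of the bounds of the form $\poly(s,\deg f)$ that appear below. Note that Theorem~\ref{thm:hs} places no restriction on the constants in a circuit.

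\begin{lemma}[The chosen pair is good]\label{lem:good}
The algorithm finds $D=\deg f$. If $D\ge1$, then lines \ref{ln:alpha}--\ref{ln:a2} produce a good pair $(\val,\va)$.
\end{lemma}

\begin{proof}
We have $\deg_tf(t\val)\le\deg f$, with equality if and only if $f^{\mathrm{top}}(\val)\ne0$. By Lemma~\ref{lem:interp}, $f^{\mathrm{top}}$ has a circuit of size $\poly(s,\deg f)$ and product-depth $\Delta$. So $\cH$ hits it, and $D=\deg f$. At each step of line~\ref{ln:alpha2}, $f^{\mathrm{top}}$ restricts to a non-zero polynomial of degree at most $D$ in the $i$-th coordinate, so a suitable value exists.

Now fix the resulting $\val$. The number of distinct roots of $f(\va+y\val)$ is at most $\sum_l\deg g_l$, with equality if and only if $\delta_{\val}(\va)\ne0$. By Corollary~\ref{cor:closure} and Lemma~\ref{lem:interp}, the coefficients of $G^*$ with respect to $y$ have circuits of size $\poly(s,D)$ and product-depth $\Delta+3$. By Lemma~\ref{lem:res}, applied to $G^*$ and the monic multiple of $\partial_yG^*$, the polynomial $\delta_{\val}$ has a circuit of size $\poly(s,D)$ and product-depth $\Delta+6$. (If $G^*$ is linear in $y$, then $\delta_{\val}=1$.) So $\cH$ hits $\delta_{\val}$, and line~\ref{ln:a} finds a good pair. Line~\ref{ln:a2} succeeds and keeps the pair good, because $\deg\delta_{\val}\le2D^2$.
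\end{proof}

Let $S_l:=\{i\in[r]:p_i\text{ divides }G_l(\vzero,y)\}$. Since the pair is good, the sets $S_l$ partition $[r]$ into non-empty parts, and
\begin{equation}\label{eq:blocks}
G_l(\vzero,y)=\prod_{i\in S_l}p_i,\qquad m_i=e_l\quad\text{for }i\in S_l.
\end{equation}

\begin{lemma}[Components correspond to factors]\label{lem:components}
The connected components of the graph are exactly the sets $S_l$.
\end{lemma}

\begin{proof}
Every irreducible factor $B$ of $F(t\vb,y)$ divides some $G_l(t\vb,y)$, and then $B(0,y)$ divides $G_l(\vzero,y)$. So every edge, and hence every component, lies inside one of the sets $S_l$. It remains to show that each component $S$ is a union of such sets.

Let $u=\prod_{i\in S}p_i^{m_i}$ and $v=F_0/u$, and let $U$ and $V$ be their lifts. Fix $\vb\in\cH$, and scale the irreducible factors of $F(t\vb,y)$ to be monic in $y$. For each such factor $B$, the indices $i$ with $p_i\mid B(0,y)$ lie either all inside $S$ or all outside $S$. Grouping the factors accordingly, we get $F(t\vb,y)=B_1B_2$ with $B_1(0,y)=u$ and $B_2(0,y)=v$. By the uniqueness in Lemma~\ref{lem:hensel}, $B_1=U(t\vb,y)$ and $B_2=V(t\vb,y)$. In particular, $U(t\vb,y)$ and $V(t\vb,y)$ have degree at most $D$ in $t$.

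Let $D<j\le2D$, and let $c'\in\Q$ be any non-root of $F_0$. The coefficient of $t^j$ in $U(t\vb,c')$ is the value of $\Hom_j(U(\vx,c'))$ at $\vb$. So this polynomial vanishes on all of $\cH$. By Lemma~\ref{lem:lift-circuit} with $E=2D$ and $e=1$, it has a circuit of size $\poly(s,D)$ and product-depth $\Delta+2$. It is therefore zero. As this holds for infinitely many $c'$, the lift $U$ has no terms of $\vx$-degree $D+1,\dots,2D$. The same is true of $V$.

Let $U'$ and $V'$ be the truncations of $U$ and $V$ to $\vx$-degree at most $D$. Then $F\equiv U'V'$ modulo $\ideal{\vx}^{2D+1}$. Both sides have $\vx$-degree at most $2D$, so $F=U'V'$. Each irreducible $G_l$ thus divides $U'$ or $V'$. Setting $\vx=\vzero$, we find that $G_l(\vzero,y)$ divides $u$ or $v$. This means that $S_l$ is contained in $S$ or is disjoint from $S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Lemma~\ref{lem:components} and \eqref{eq:blocks}, the last loop runs once for each irreducible factor $g_l$, with $u=G_l(\vzero,y)^{e_l}$ and $e=e_l$. By \eqref{eq:factor}, the circuit it outputs computes $g_l(\vx)/g_l(\vp)$. Since
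\[
f(\vx)=f(\vp)\prod_l\bigl(g_l(\vx)/g_l(\vp)\bigr)^{e_l},
\]
the output is the factorization of $f$.

The coordinates of $\val$ and $\va$ are at most $2D^2$. By Lemma~\ref{lem:eval} and Theorem~\ref{thm:bivariate}, the number $f^{\mathrm{top}}(\val)$, the polynomial $F_0$ and its factors all have bit-size $s^{O(\Delta)}$. Lemma~\ref{lem:lift-circuit} then shows that the output circuits have bit-size $s^{O(\Delta)}$ and product-depth $\Delta+2$.

For the running time, Theorem~\ref{thm:hs} is invoked with $L=4^{\Delta+6}C'\Delta\log s$. This is $(\log s)^{O(1)}$, because $\Delta\le\log\log s$. So the time needed to list $\cH$, and with it the total bit-length of $\cH$, is $2^{(\log s)^{O(4^\Delta)}}$. The remaining steps are evaluations of $f$, interpolation, univariate gcds (to count distinct roots), factorization of dense polynomials in at most two variables, and calls to Lemma~\ref{lem:lift-circuit}. Together they take time polynomial in $s^\Delta$ and the total bit-length of $\cH$. \qed

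\subsection{Proof of Corollary~\ref{cor:sparse}}

For the first item, factor $f$ using Theorem~\ref{thm:main}. Run the algorithm of Theorem~\ref{thm:bt} on each output circuit with sparsity bound $m$, stopping it if it exceeds its time bound of $\poly(s,m)$. If it returns a polynomial with at most $m$ monomials, use Theorem~\ref{thm:hs} to test whether this polynomial equals the factor. The factors that pass the test are exactly those with at most $m$ monomials.

For the second item, factor both $f$ and $g$. Two non-zero polynomials $h$ and $h'$ are proportional if and only if $h(\vp)h'-h'(\vp)h=0$, where $\vp$ is any point with $h(\vp)\ne0$. So Theorem~\ref{thm:hs} lets us match the factors of $g$ with those of $f$, and it remains to compare multiplicities. \qed

\begin{thebibliography}{BKRRSS26}\small

\bibitem[AF22]{AF22} R.~Andrews and M.~A.~Forbes. Ideals, determinants, and straightening: proving and using lower bounds for polynomial ideals. STOC 2022.

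\bibitem[AGKST23]{AGKST23} P.~Amireddy, A.~Garg, N.~Kayal, C.~Saha and B.~Thankey. Low-depth arithmetic circuit lower bounds via shifted partials. arXiv:2211.07691. Conference version in ICALP 2023.

\bibitem[AW24]{AW24} R.~Andrews and A.~Wigderson. Constant-depth arithmetic circuits for linear algebra problems. FOCS 2024.

\bibitem[BDS22]{BDS22} C.~S.~Bhargav, S.~Dutta and N.~Saxena. Improved lower bound, and proof barrier, for constant depth algebraic circuits. MFCS 2022.

\bibitem[BKRRSS25]{BKRRSS25} S.~Bhattacharjee, M.~Kumar, S.~S.~Rai, V.~Ramanathan, R.~Saptharishi and S.~Saraf. Closure under factorization from a result of Furstenberg. arXiv:2506.23214, 2025.

\bibitem[BKRRSS26]{BKRRSS26} S.~Bhattacharjee, M.~Kumar, S.~S.~Rai, V.~Ramanathan, R.~Saptharishi and S.~Saraf. Deterministic factorization of constant depth circuits from whitebox PIT. arXiv:2611.09035, 2026.

\bibitem[BKRS26]{BKRS26} S.~Bhattacharjee, R.~Kothary, S.~S.~Rai and S.~Saraf. Deterministic algorithms for low individual degree factors of sparse polynomials. arXiv:2606.27293, 2026.

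\bibitem[BKRSS25]{BKRSS25} S.~Bhattacharjee, M.~Kumar, V.~Ramanathan, R.~Saptharishi and S.~Saraf. Deterministic factorization of constant-depth algebraic circuits in subexponential time. FOCS 2025.

\bibitem[BSV20]{BSV20} V.~Bhargava, S.~Saraf and I.~Volkovich. Deterministic factorization of sparse polynomials with bounded individual degree. \emph{J.~ACM} 67(2), 2020.

\bibitem[BT88]{BT88} M.~Ben-Or and P.~Tiwari. A deterministic algorithm for sparse multivariate polynomial interpolation. STOC 1988.

\bibitem[CKS19]{CKS19} C.-N.~Chou, M.~Kumar and N.~Solomon. Closure results for polynomial factorization. \emph{Theory of Computing} 15, 2019.

\bibitem[CS26]{CS26} A.~Chuyoon and A.~Shpilka. On factorization of sparse polynomials of bounded individual degree. arXiv:2603.07589, 2026.

\bibitem[DST24]{DST24} P.~Dutta, A.~Sinhababu and T.~Thierauf. Derandomizing multivariate polynomial factoring for low degree factors. RANDOM 2024.

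\bibitem[For24]{For24} M.~A.~Forbes. Low-depth algebraic circuit lower bounds over any field. CCC 2024.

\bibitem[Kal85]{K85} E.~Kaltofen. Polynomial-time reductions from multivariate to bi- and univariate integral polynomial factorization. \emph{SIAM J.~Comput.} 14(2), 1985.

\bibitem[Kal89]{K89} E.~Kaltofen. Factorization of polynomials given by straight-line programs. In \emph{Randomness and Computation}, JAI Press, 1989.

\bibitem[KI04]{KI04} V.~Kabanets and R.~Impagliazzo. Derandomizing polynomial identity tests means proving circuit lower bounds. \emph{Comput.\ Complexity} 13, 2004.

\bibitem[KLSS14]{KLSS14} N.~Kayal, N.~Limaye, C.~Saha and S.~Srinivasan. An exponential lower bound for homogeneous depth four arithmetic formulas. FOCS 2014.

\bibitem[KRS24]{KRS24} M.~Kumar, V.~Ramanathan and R.~Saptharishi. Deterministic algorithms for low degree factors of constant depth circuits. SODA 2024.

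\bibitem[KRSV24]{KRSV24} M.~Kumar, V.~Ramanathan, R.~Saptharishi and B.~L.~Volk. Towards deterministic algorithms for constant-depth factors of constant-depth circuits. arXiv preprint, March 2024.

\bibitem[KSS15]{KSS15} S.~Kopparty, S.~Saraf and A.~Shpilka. Equivalence of polynomial identity testing and polynomial factorization. \emph{Comput.\ Complexity} 24, 2015.

\bibitem[KT90]{KT90} E.~Kaltofen and B.~M.~Trager. Computing with polynomials given by black boxes for their evaluations. \emph{J.~Symbolic Comput.} 9(3), 1990.

\bibitem[LLL82]{LLL82} A.~K.~Lenstra, H.~W.~Lenstra and L.~Lov\'asz. Factoring polynomials with rational coefficients. \emph{Math.\ Ann.} 261, 1982.

\bibitem[LST21]{LST21} N.~Limaye, S.~Srinivasan and S.~Tavenas. Superpolynomial lower bounds against low-depth algebraic circuits. FOCS 2021.

\bibitem[NW94]{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J.~Comput.\ System Sci.} 49(2), 1994.

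\bibitem[OAI26]{OAI26} OpenAI. Homogeneous depth-five lower bounds for iterated matrix multiplication. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[SV10]{SV10} A.~Shpilka and I.~Volkovich. On the relation between polynomial identity testing and finding variable disjoint factors. ICALP 2010.

\bibitem[SW01]{SW01} A.~Shpilka and A.~Wigderson. Depth-3 arithmetic circuits over fields of characteristic zero. \emph{Comput.\ Complexity} 10, 2001.

\end{thebibliography}

\appendix
\section{Building blocks}\label{sec:blocks}

\subsection{Interpolation and evaluation}

\begin{lemma}[Interpolation]\label{lem:interp}
If $\Phi(\vx,t)$ has degree at most $D$ in $t$, then each of its coefficients with respect to $t$ is a linear combination of $\Phi(\vx,0),\dots,\Phi(\vx,D)$, with rational multipliers computable in time $\poly(D)$. Consequently, if $f$ has degree at most $D$ and a circuit of size $s$ and product-depth $\Delta$, then $\Hom_j(f)$ and $\Hom_{\le j}(f)$ have circuits of size $\poly(s,D)$ and product-depth $\Delta$.
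\end{lemma}

\begin{proof}
Invert the Vandermonde matrix on the points $0,\dots,D$. For the second statement, take $\Phi=f(t\vx)$.
\end{proof}

\begin{lemma}[Evaluation]\label{lem:eval}
A circuit over $\Q$ of bit-size $s$ and product-depth $\Delta\ge1$ can be evaluated at a rational point of bit-length $\beta$ in time $\poly(s^\Delta,\beta)$.
\end{lemma}

\begin{proof}
Merging adjacent sum gates gives at most $2\Delta+1$ layers, with constants of $\poly(s)$ bits. Each layer multiplies the bit-length of the values by at most $\poly(s)$.
\end{proof}

\subsection{Dense factorization and sparse interpolation}

\begin{theorem}[\cite{LLL82,K85}]\label{thm:bivariate}
A polynomial over $\Q$ in one or two variables can be factored into irreducibles deterministically, in time polynomial in its degree and the bit-length of its coefficients.
\end{theorem}

\begin{theorem}[\cite{BT88}]\label{thm:bt}
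Let $g\in\Q[x_1,\dots,x_n]$ have degree at most $D$ and at most $m$ monomials, and let $\pi_i$ be the $i$-th prime. The monomials and coefficients of $g$ can be computed deterministically from the values $g(\pi_1^j,\dots,\pi_n^j)$ for $0\le j<2m$, in time polynomial in $n$, $m$, $D$ and the bit-length of these values.
\end{theorem}

\subsection{Resultants in constant depth}

The following result is due to Andrews and Wigderson \cite{AW24}. We recall a proof to make the depth explicit.

\begin{lemma}\label{lem:res}
The resultant of two monic polynomials $A$ and $B$ of degrees $1\le D_1,D_2\le D$, viewed as a polynomial in their coefficients, has a circuit over $\Q$ of size $\poly(D)$ and product-depth $3$.
\end{lemma}

\begin{proof}
Let $\theta_i$ be the roots of $A$ and $\eta_j$ the roots of $B$. For $r\ge1$, the power sum $\sum_i\theta_i^r$ is $-r$ times the coefficient of $t^r$ in $\ln(t^{D_1}A(1/t))$, and likewise for $B$. By the binomial theorem, $P_r:=\sum_{i,j}(\theta_i-\eta_j)^r$ is a bilinear expression in these power sums. The resultant is, up to sign, the coefficient of $t^{D_1D_2}$ in
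\[
\prod_{i,j}\bigl(1-t(\theta_i-\eta_j)\bigr)=\exp\Bigl(-\sum_{r\ge1}P_r\,t^r/r\Bigr).
\]
Truncate all the series at order $D_1D_2$, and extract coefficients using Lemma~\ref{lem:interp}, which sets $t$ to constants. Each of the three steps uses one layer of product gates.
\end{proof}

\subsection{Ratios of binomial coefficients}

\begin{lemma}\label{lem:binom}
Let $\frac12\le\rho\le3$, $d\ge1$, $n\ge14d^2$ and $c=\lfloor n/(1+\rho)\rfloor$. For $0\le i\le d$,
\[
\tfrac12\,\rho^i\ \le\ \binom n{c+i}\Big/\binom nc\ \le\ 2\rho^i.
\]
\end{lemma}

\begin{proof}
Put $c^*=n/(1+\rho)$. Then $c^*\ge n/4$ and $n-c^*=\rho c^*\ge n/3$. For $0\le r<d$, write $c+r=c^*+\tau$, where $-1<\tau\le d-1$. We have
\[
\binom n{c+r+1}\Big/\binom n{c+r}=\frac{n-c-r}{c+r+1}=\rho\cdot\frac{1-\tau/(\rho c^*)}{1+(\tau+1)/c^*}.
\]
In the last fraction, the numerator lies in $[1-3d/n,\,1+3d/n]$ and the denominator lies in $[1,\,1+4d/n]$. So the fraction lies in $[1-7d/n,\,1+3d/n]$. A product of at most $d$ such numbers is at least $1-7d^2/n\ge\frac12$ and at most $e^{3d^2/n}\le2$.
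\end{proof}

\end{document}
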